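# The fundamental lemma for Lie algebras by duality of point counts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Ngô's theorems, the endoscopic and the non-standard fundamental lemma for Lie algebras, when the residue characteristic does not divide the order of the Weyl group. We apply Poincaré duality to the *difference* of two point counts of Hitchin fibres. An elementary property of exponential polynomials then reduces the comparison to a computation in $\mathfrak{sl}_2$. We use neither perverse sheaves and the support theorem, nor Langlands duality of Hitchin systems and $p$-adic integration on stacks.

## 1. Introduction

### 1.1. The theorem

Let $k=\mathbb F_q$ have characteristic $p$, and put $O=k[[t]]$, $F=k((t))$ and $\breve F=\bar k((t))$. Write $k_n$, $F_n$ for the unramified extensions of degree $n$, $\sigma$ for Frobenius, and $I$ for inertia. A group or automorphism in a subscript denotes coinvariants.

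A reductive group scheme $G$ over $O$ is defined over $k$. It is the twist of a pinned split group $\mathbb G$ by a pinned automorphism $\theta$ of finite order. Let $\Lambda$ be the cocharacter lattice, $r$ its rank, $\mathfrak t=\Lambda\otimes k$, $\Phi$ the set of roots and $W$ the Weyl group. **We assume $p\nmid |W|$.** Let $\chi:\mathfrak g\to\mathfrak c$ be the adjoint quotient and $D_G=\prod_{\alpha\in\Phi}\alpha$ the discriminant.

Let $a\in\mathfrak c(O)$ with $D_G(a)\ne0$. Choose $\gamma_0\in\mathfrak g(O)$ above $a$ with regular reduction, for example the value of a Kostant section. Let $T$ be its centralizer. Each $\gamma\in\mathfrak g(F)$ above $a$ has an invariant relative to $\gamma_0$,
$$\operatorname{inv}(\gamma)\in H^1(F,T)\subset X_*(T)_{\rm Gal}.$$
For a Galois-invariant character $\xi$ of $X_*(T)$, put
$$I_G^\xi(a)=|D_G(a)|^{1/2}\sum_\gamma \xi(\operatorname{inv}\gamma)\int_{G_\gamma(F)\backslash G(F)}1_{\mathfrak g(O)}(\operatorname{Ad}(g)^{-1}\gamma)\,\frac{dg}{\omega_T}.$$
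The sum is over the $G(F)$-classes above $a$, and $G(O)$ has volume $1$. The measure on $G_\gamma(F)=T(F)$ is $\omega_T=|d\log x_1\wedge\dots\wedge d\log x_r|$, for a basis $(x_i)$ of $X^*(T)$. We show in §3 that the choice of $\gamma_0$ does not matter. By the Weyl integration formula,
$$I_G^\xi(a)=\frac{q^{\dim G}}{|G(k)|}\int_{\chi^{-1}(a)(O)}\xi(\operatorname{inv}x)\,\Big|\frac{dx}{da}\Big|.\tag{1}$$

We compare $G$ with a second group $H$ in two situations.

* **Endoscopic case.** Fix a character $\kappa:\Lambda\to\mathbb C^\times$. Put $\Phi_H=\{\alpha:\kappa(\alpha^\vee)=1\}$, with Weyl group $W_H$. Fix a coset $W_H\theta_H\subset W\theta$ that fixes $\kappa$, with $\theta_H$ chosen to preserve $\Phi_H^+=\Phi_H\cap\Phi^+$. Then $H$ is the group defined by $(\Lambda,\Phi_H,\theta_H)$.
* **Non-standard case.** The root datum of $H$ is isogenous to that of $G$, as in [N, §1.12]. Thus the cocharacter lattices are identified over $\mathbb Z_{(p)}$, compatibly with $\theta$ and with the lines spanned by roots and coroots. Put $\kappa=1$, $W_H=W$ and $\theta_H=\theta$.

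In both cases there is a finite map $\nu:\mathfrak c_H\to\mathfrak c$, which we often omit from the notation.

**Theorem.** *For every $a\in\mathfrak c_H(O)$ with $D_G(a)\neq0$, we have $I_G^\kappa(a)=I_H^1(a)$.*

For non-integral $a$ the orbital integrals on both sides vanish. So this is Theorems 1 and 2 of [N] in equal characteristic, which is the case proved there. Ngô obtains unequal characteristic by quoting Waldspurger's transfer theorem [W], and that step is unchanged here.

### 1.2. Previous proofs

Ngô's proof [N] uses Deligne's purity theorem, the decomposition theorem and his support theorem. The support theorem requires the Picard stack of the regular centralizer, its Néron models and component groups, a polarization of its Tate module, and a freeness theorem for perverse cohomology. The same framework underlies the weighted fundamental lemma, up to its recent proof for non-split groups [HD].

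The simplest general proof I know of is due to Groechenig, Wyss and Ziegler [GWZ], for large $p$; see [FLW] for a motivic version. It replaces the decomposition and support theorems by $p$-adic integration on Deligne–Mumford stacks. It also needs the Picard stack, the duality of generic Hitchin fibres for Langlands dual groups, Tate duality, Hasse invariants of gerbes, and a description of the inertia stack. It relies on [N, §§4 and 8] for the basic geometry and for the passage to the local statement.

### 1.3. What is new

The proof below uses none of these tools, and no lemma of [N] or [GWZ]. Its only sheaf theory is the trace formula and Poincaré–Verdier duality.

The new step is Proposition 10. At a point of the Hitchin base, the difference of the two normalized counts over $k_n$ factors as $L(n)e(n)$. Here $L(n)$ is an Artin $L$-value, and $e(n)$ is an exponential polynomial bounded for $n>0$. At a general point of a component $Z$ of the support of the difference, duality gives
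$$|e(-n)|=q^{\,n(\delta-\operatorname{codim}Z)}\,|e(n)|,$$
where $\delta$ is the usual singularity invariant. This forces $\operatorname{codim}Z\le\delta$. A volume estimate then shows that almost all points of $Z$ have only the simplest rank-one singularities. For those, $e=0$ by direct computation. The argument proves the fundamental lemma but does not recover the support theorem.

The surrounding ideas are borrowed, although I prove what I use:

* The global set-up and the return to the local statement follow [N].
* Bounding supports by duality is due to Goresky and MacPherson (see the appendix of [N]). That an abelian factor improves their bound is Ngô's insight.
* Lemma 2 goes back to [LL], and Lemma 4 is a crude form of [GKM2].
* The properness argument follows Langton, Faltings and Chaudouard–Laumon [CL].
* The count in §6 follows Langlands, Kottwitz [K1] and [GKM1].

## 2. Standard facts

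We use the theorems of Lang, Hensel, Lang–Weil, Chebotarev and Grunwald–Wang, together with the following results.

**(F1) Lie algebras** [J, R, SS]. Since $p\nmid|W|$:

* $\mathfrak g=\operatorname{Lie}Z(G)\oplus\mathfrak g_{\rm sc}$ has a nondegenerate invariant form.
* $\mathfrak c$ is a form of $\mathfrak t/W$. It is a graded affine space whose degrees sum to $r+|\Phi|/2$. The Jacobian of $\mathfrak t\to\mathfrak t/W$ is a nonzero multiple of $\prod_{\alpha>0}\alpha$.
* $\chi$ is smooth on the regular locus, and each geometric fibre contains one regular orbit.
* Centralizers are smooth. That of a semisimple element is geometrically a Levi subgroup $M$. That of a regular element with this semisimple part is commutative, and is the product of $Z(M)$ and a connected unipotent group.
* Let $x_-$ be the sum of the negative simple root vectors. Then $x_-+\mathfrak b$ consists of regular elements and contains a Kostant section $\epsilon$. The elements $u^2\epsilon(a)$ and $\epsilon(u^2\cdot a)$ are conjugate by $(2\rho^\vee)(u)^{\pm1}$.

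**(F2) Tori** [K2, §7; PR]. A torus over $\breve F$, or over the function field of a curve over an algebraically closed field, has trivial $H^1$. For a torus $T$ over $F$, the Kottwitz homomorphism $T(\breve F)\to X_*(T)_I$ induces an isomorphism $T(\breve F)_\sigma\cong X_*(T)_{\rm Gal}$. The torsion subgroup of this group is $H^1(F,T)$. It also induces $T(F)/T(F)_0\cong(X_*(T)_I)^\sigma$, where $T(F)_0$ is the parahoric subgroup.

**(F3) Ono's formula and Weil's theorem** [On, Oe]. Let $K=k(X)$, with $X$ of genus $g$. Let $T$ be a tamely ramified $K$-torus of rank $r$ that is anisotropic over $\bar k(X)$. Put $V=X_*(T)\otimes\mathbb Q$ and $c_v=r-\dim V^{I_v}$. Let $L$ and $L_v$ be the values at $1$ of the Artin $L$-function of $V$ and of its local factors. Then
$$L=\prod_{i=1}^{2h}(1-z_i/q),\qquad |z_i|=q^{1/2},\qquad 2h=r(2g-2)+\sum_vc_v\deg v,$$
and passing to $k_n$ replaces $z_i/q$ by $(z_i/q)^n$. For the measure $\prod_vL_v\,\omega_{T,v}$,
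$$\operatorname{vol}\big(T(K)\backslash T(\mathbb A)\big)=q^{r(g-1)}\,L\,\frac{|X_*(T)_{\rm Gal}|}{|\ker^1(K,T)|}.$$

**(F4) Affine Springer fibres** [KL, Bz]. For $\gamma$ and $T$ as in §1.1, put $c=r-\operatorname{rank}X_*(T)^I$. Then $\delta_G=(v(D_G(a))-c)/2$ is a nonnegative integer. The set
$$\mathcal X_\gamma=\{g\in G(\breve F)/G(\breve O):\operatorname{Ad}(g)^{-1}\gamma\in\mathfrak g(\breve O)\}$$
is the union of the translates, by the elements $\lambda(t)$ with $\lambda\in X_*(T)^I$, of one projective variety of dimension at most $\delta_G$. For all $p\nmid|W|$, see [BKV, §4]. That paper treats the fibre in the affine flag variety, which maps onto $\mathcal X_\gamma$.

**(F5) Bundles.** Bundles under a reductive group scheme on a projective curve form an algebraic stack, locally of finite type and with affine diagonal. They can be glued along formal discs [BL]. A $\mathbb G$-bundle has a unique Harder–Narasimhan reduction, and the bundles of bounded Harder–Narasimhan type form a stack of finite type [Be, S]. Torsors under a reductive group scheme extend across finitely many closed points of a regular surface [CS, Theorem 6.13].

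**(F6) Cohomology** [D]. Fix $\ell\ne p$ and identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$. We use proper base change and the trace formula, also for Frobenius composed with an automorphism of finite order. A class in the Grothendieck group of constructible sheaves is determined by its trace functions over all the fields $k_n$. Verdier duality $\mathbb D$ commutes with proper direct image. On a smooth variety of dimension $z$, it sends a lisse sheaf $\mathcal E$ to $\mathcal E^\vee(z)[2z]$. The same holds for the constant sheaf on the coarse space of a smooth separated Deligne–Mumford stack, since that space has finite quotient singularities.

Finally, an *exponential polynomial* is a function $n\mapsto\sum c_iz_i^n$ on $\mathbb Z$, with finitely many distinct $z_i\in\mathbb C^\times$. Each term is a linear combination of translates of the whole function. This gives the following two facts, which also hold on any arithmetic progression.

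* **(E1)** An exponential polynomial that vanishes for all large $n$ is zero.
* **(E2)** An exponential polynomial that is bounded as $n\to+\infty$ and tends to $0$ as $n\to-\infty$ is zero. Indeed, a nonzero term would have both $|z_i|\le1$ and $|z_i|>1$.

## 3. Reductions

We argue by induction on $|\Phi|$, for all $k$ at once. The case $\Phi=\emptyset$ follows from (1), since isogenous tori have equally many $k$-points. Let $Q^\vee\subset P^\vee$ be the coroot and coweight lattices.

**(a) The centre does not matter.** Restrict the datum to $Q^\vee$, obtaining a pair $(G_{\rm sc},H')$. Put $Z=Z(G)^0$. The maps $Z\times G_{\rm sc}\to G$ and $Z\times H'\to H$ are étale isogenies. They preserve Lie algebras and numbers of $k$-points, and $\operatorname{inv}$ is functorial. By (1), passing to $(G_{\rm sc},H')$ multiplies both sides of the theorem by the same factor. In the non-standard case we pass to $(G_{\rm sc},H_{\rm sc})$ in the same way.

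Conversely, every endoscopic datum for $G_{\rm sc}$ extends to a group with connected centre. Take $\Lambda_1=Q^\vee\oplus P^\vee$, with roots $(x,y)\mapsto\alpha(y)$ and coroots $(\alpha^\vee,\alpha^\vee)$. Let $\theta_H$ act diagonally, and put $\kappa_1(x,y)=\kappa(x)$.

When the centre is connected, regular centralizers are connected. By Lang and Hensel, all choices of $\gamma_0$ are then $G(O)$-conjugate. Hence $I^\kappa_G$ never depends on $\gamma_0$. For other characters $\xi$, which occur only in §6, we use the Kostant section.

**(b) We may take $\Phi$ irreducible.** Otherwise $G_{\rm sc}$ is a product of Weil restrictions of groups with fewer roots. The datum and both integrals decompose accordingly, by Shapiro's lemma.

**(c) We may assume that no nonzero $\lambda\in Q^\vee$ is fixed by $W_H$ and $\theta_H$.** This is automatic in the non-standard case. In the endoscopic case, take $G=G_{\rm sc}$ and conjugate the datum so that such a $\lambda$ is dominant. Then $\theta\lambda=\lambda$. The datum is therefore also a datum for the proper standard Levi subgroup $M$ centralizing $\lambda$.

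The map $H^1(F,M)\to H^1(F,G)$ has trivial kernel, so the rational classes for $M$ and $G$ correspond. Their normalized orbital integrals agree by the Iwasawa decomposition. The base points also correspond: adding the missing negative simple root vectors to a Kostant element of $M$ gives a $G(F)$-conjugate element of $x_-+\mathfrak b(O)$. Thus $I_G^\kappa=I_M^\kappa$, and induction applies.

**(d) In the endoscopic case we may combine (c) with a connected centre.** By (c), the invariants of $W_H$ and $\theta_H$ in $\Lambda_1$ are $N\oplus0$, where $N=(Q^\vee)^{\theta_H}$. Since $N$ injects into $(P^\vee)_{\theta_H}$, the character $\kappa|_N$ extends to a $\theta_H$-invariant character $\psi$ of $P^\vee$. Now use the lattice $(Q^\vee/N)\oplus P^\vee$ with the character $\kappa(x)\psi(x-y)^{-1}$. The centre is still connected, so the stabilizer of $\kappa$ in $W$ is $W_H$, by Steinberg's connectedness theorem [St].

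Let $m$ be the order of $\theta_H$ and put $\Gamma=\mathbb Z/m$. Then $\theta^m=1$, since $\theta^m$ lies in $W$ and preserves $\Phi^+$. Put $\widetilde W=W\rtimes_\theta\Gamma$, which contains $\widetilde W_H=W_H\rtimes_{\theta_H}\Gamma$. For irreducible $\Phi$, every prime dividing $|\operatorname{Aut}\Phi|$ divides $|W|$. So from now on, in both cases,
$$p\nmid|\widetilde W|,\qquad \Lambda^{\widetilde W_H}=0,\qquad \operatorname{Stab}_{\widetilde W}(\kappa)=\widetilde W_H.\tag{2}$$

## 4. Four local lemmas

In this section the residue field may be any finite extension of the original one, and Frobenius may act through any element of $\Gamma$.

Let $a\in\mathfrak c_H(O)$ with $D_G(a)\neq0$, and lift it to $y\in\mathfrak t(F^{\rm sep})$. The element $y$ is integral. It is fixed by the Galois action twisted by a unique homomorphism $\rho:\operatorname{Gal}_F\to\widetilde W_H$ lifting the given map to $\Gamma$. This $\rho$ is tame, and it gives the Galois action on $X_*(T)=\Lambda$. With $V=\Lambda\otimes\mathbb Q$, put
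$$c=r-\dim V^I,\qquad \delta(a)=\tfrac12\big(v(D_H(a))-c\big),\qquad L=\det(1-q^{-1}\sigma\mid V^I)^{-1},$$
$$e_G(a)=I_G^\kappa(a)/L,\qquad e_H(a)=I_H^1(a)/L.$$

Let $\mathfrak t_\rho$ be the $O$-lattice of all integral elements fixed by the twisted action. Over $\breve O$ it has a basis $t^{j_i}\mathbf e_i$, where the $\mathbf e_i\in\mathfrak t(\bar k)$ are eigenvectors of inertia and $0\le j_i<1$. Exactly $c$ of the $j_i$ are nonzero. These are symmetric under $j\mapsto1-j$, because $V$ is rational. Hence, for the measure defined by a basis of $\Lambda$,
$$\operatorname{vol}(\mathfrak t_\rho)=q^{-c/2}.\tag{3}$$

Put $R=\prod_{\alpha\in\Phi^+}\alpha\cdot\prod_{\alpha\in\Phi_H^+}\alpha$, so that $R^2=\pm D_GD_H$. The polynomial $R$ is $W_H$-invariant, and $\Gamma$-invariant up to sign. Its divisor in $\mathfrak t/W_H$ is reduced, because its order along each root hyperplane equals the ramification index of $\mathfrak t\to\mathfrak t/W_H$ there.

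Call $a$ **simple** if $v(D_G(a))\le2$ and the reduction of $y$ lies on at most one root hyperplane of $G$.

**Lemma 1.** *If $a'\equiv a \pmod{t^{2v(R(a))+1}}$, then $a$ and $a'$ have the same $v(R)$, $\delta$, $e_G$ and $e_H$. One is simple if and only if the other is.*

*Proof.* Let $P_1,\dots,P_r:\mathfrak g\to\mathfrak g$ be the gradients of basic invariants defined over $k$. For $u\in O^r$, put
$$\Psi_u(x)=x+\sum u_iP_i(x).$$
This map is $G$-equivariant, and $\Psi_u(y)\in\mathfrak t_\rho$. The image of $\Psi_u(y)$ in $\mathfrak c_H$ is a polynomial function of $u$ over $O$. By (F1), its Jacobian at $u=0$ is a unit times $R(a)$. By Hensel's lemma it takes the value $a'$ at some $u$ divisible by $t^{v(R(a))+1}$. Then $y$ and $\Psi_u(y)$ have the same $\rho$ and the same root valuations.

The map $\Psi_u$, and the map it induces on $\mathfrak c$, are congruent to the identity modulo $t$. So $\Psi_u$ gives a measure-preserving bijection $\chi^{-1}(a)(O)\to\chi^{-1}(a')(O)$. It preserves reductions, and by equivariance it preserves centralizers and $\operatorname{inv}$. Formula (1) gives $e_G(a')=e_G(a)$. The same argument for the pair $(H,H)$ treats $e_H$. ∎

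**Lemma 2.** *If $a$ is simple, then $e_G(a)=e_H(a)>0$. Both equal $1$ if $D_G(a)$ is a unit. If $v(R(a))\le1$, then $a$ is simple and $\delta(a)=0$.*

*Proof.* Let $J$ be the centralizer of the reduction of $\gamma_0$. By Lang's theorem, the regular orbit in the special fibre has $|G(k)|/|J^0(k)|$ rational points. On elements with regular reduction we have $\kappa(\operatorname{inv})=1$, by §3(a). So these elements contribute $q^r/|J^0(k)|$ to (1). If $D_G(a)$ is a unit, there are no other elements and this number is $L$.

Now suppose that exactly one pair of roots $\pm\alpha$ vanishes on the reduction of $y$. The contribution just computed is
$$\zeta=\det(1-q^{-1}\sigma\mid V^{s_\alpha})^{-1}.$$
The semisimple parts of the reductions of elements of $\chi^{-1}(a)(O)$ form one $G(k)$-class. Let $M$ be the centralizer of one of them. It has semisimple rank one. At the relevant points, $G\times\mathfrak m\to\mathfrak g$ is smooth and $\mathfrak c_M\to\mathfrak c$ is étale. So every element of $\chi^{-1}(a)(O)$ is $G(O)$-conjugate to $z+x$, with $z$ central in $\mathfrak m$ and $x\in\mathfrak{sl}_2(O)$. Here $z$ and $u=-\det x$ are determined by $a$, and $v(u)=v(D_G(a))$.

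The reduction is non-regular exactly when $t$ divides $x$. If $v(u)=1$ this is impossible, and $I_G^\kappa=\zeta$.

If $v(u)=2$, then $T$ is unramified and Frobenius acts on $\alpha$ by a sign $\varepsilon$. When $t$ divides $x$, the element $x/t$ has regular semisimple reduction. So the non-regular elements form one $G(O)$-orbit, with stabilizer $T(O)$. Its mass in (1) is $q^{-1}L=\zeta/(q-\varepsilon)$. A regular and a non-regular choice of $x$ are
$$\begin{pmatrix}0&u\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&u/t\\t&0\end{pmatrix}.$$
These are $\mathrm{SL}_2(F)$-conjugate exactly when $t$ is a norm from $F[X]/(X^2-u)$, that is, when $\varepsilon=1$. Otherwise their relative invariant is the class of $\alpha^\vee$. Therefore
$$I_G^\kappa=\zeta\Big(1+\frac1{q-1}\Big)\ \text{ if }\varepsilon=1,\qquad I_G^\kappa=\zeta\Big(1+\frac{\kappa(\alpha^\vee)}{q+1}\Big)\ \text{ if }\varepsilon=-1.$$

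If $\ker\alpha$ is a root hyperplane of $H$, then $\kappa(\alpha^\vee)=1$, and the same computation gives the same value for $I_H^1$.

If it is not, then $D_H(a)$ is a unit. So $T$ is unramified, $v(u)=2$, and $I_H^1=L=\zeta q/(q-\varepsilon)$. When $\varepsilon=-1$, Galois invariance gives $\kappa(\alpha^\vee)=\kappa(\alpha^\vee)^{-1}$, so $\kappa(\alpha^\vee)=-1$. For either sign, $I_G^\kappa=I_H^1$.

Finally, if $v(R)\le1$, then $(v(D_G),v(D_H))$ is $(0,0)$, $(2,0)$ or $(1,1)$. As $\delta$ is a nonnegative integer, $\delta=0$ and $c=v(D_H)$. In the first two cases the valuations $v(\alpha(y))$ for $\alpha>0$ are integers with sum at most $1$. In the third, inertia acts by a reflection, so they lie in $\frac12\mathbb Z$ and have sum $\frac12$. In each case at most one is nonzero. ∎

**Lemma 3.** *Fix $a$. There is an integer $m'$ such that, for positive $n$ prime to $m'$, the values of $e_G(a)$ and $e_H(a)$ computed over $F_n$ are given by exponential polynomials that are bounded for $n>0$.*

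*Proof.* We treat $G$; the proof for $H$ is the same. Take $m'$ sufficiently divisible. For $n$ prime to $m'$, the image of $\rho$ does not change over $F_n$. Restriction from $F$ to $F_n$ is multiplication by $n$ on the torsion of $\Lambda_{\rm Gal}$, and likewise on $H^1(F,G)$. So representatives $\gamma_i$ of the rational classes over $F$ remain representatives over $F_n$, with $\kappa_i=\kappa(\operatorname{inv}\gamma_i)$ replaced by $\kappa_i^n$.

By (F4), $\mathcal X_{\gamma_i}=\Lambda^IY$ for a projective variety $Y$ of dimension at most $\delta_G$, which we may take to be defined over $k$. The lattice $\Lambda^I$ acts freely, and only finitely many translates of $Y$ meet $Y$.

Put $\Lambda_0=\Lambda^{\rm Gal}$. If $\lambda Y$ has a $\sigma^n$-fixed point, then $(\sigma^n\lambda-\lambda)Y$ meets $Y$. This confines $\lambda$ to finitely many cosets of $\Lambda_0$, independently of $n$. After enlarging $Y$, we may therefore assume $\mathcal X_{\gamma_i}(k_n)\subset\Lambda_0Y$ for all such $n$.

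Order $\Lambda_0$ lexicographically. The variety $Y_i=Y\setminus\bigcup_{\lambda>0}\lambda Y$ meets each $\Lambda_0$-orbit in $\Lambda_0Y$ exactly once. So the orbital integral of $\gamma_i$ over $F_n$ is
$$|Y_i(k_n)|\big/\operatorname{vol}(\Lambda_0\backslash T(F_n)).$$

By tameness, the parahoric model of $T$ has Lie algebra $\mathfrak t_\rho$, and the toric part of its special fibre has cocharacter space $V^I$. So (3) gives $\operatorname{vol}T(F)_0=q^{-c/2}/L$, and similarly over $F_n$. By (F2), the index $C$ of $\Lambda_0T(F_n)_0$ in $T(F_n)$ does not depend on $n$. Altogether,
$$e_G(a;F_n)=C^{-1}q^{-n\delta_G}\sum_i\kappa_i^n\,|Y_i(k_n)|.$$
This is an exponential polynomial. It is bounded because $\dim Y_i\le\delta_G$. ∎

**Lemma 4.** *Give $\mathfrak c_H(O)$ volume $1$. There is a constant $C$, depending only on $|W|$, such that*
$$\operatorname{vol}\{a:\delta(a)=j\}\le Cq^{-j-1}\quad(j\ge1),$$
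$$\operatorname{vol}\{a:\delta(a)=j,\ a\text{ not simple}\}\le Cq^{-j-2}\quad(j\ge0).$$

*Proof.* The tame Galois group has two generators, so there are at most $|W|^2$ possibilities for $\rho$. Fix one. The Jacobian of $\mathfrak t_\rho\to\mathfrak c_H(O)$ has absolute value $|D_H|^{1/2}=q^{-\delta-c/2}$. By (3), a subset of $\mathfrak t_\rho$ of relative measure $\eta$ on which $\delta=j$ has image of volume at most $\eta\,q^{-j-c}$. This suffices when $c\ge2$.

If $c=1$, inertia acts by a reflection $s_\alpha$. Then $y=y_0+t^{1/2}y_1+\cdots$, with $\alpha(y_0)=0$ and $y_1\in\bar k\alpha^\vee$. The image of $y$ is simple unless $y_1=0$ or $y_0$ lies on a second root hyperplane. Each of these is a nontrivial linear condition, so the non-simple elements have $\eta=O(q^{-1})$.

If $c=0$, write $y=y_0+ty_1+\cdots$. The condition $\delta>0$ forces some $\alpha(y_0)=0$, which gives $\eta=O(q^{-1})$. Non-simplicity forces either $y_0$ onto two distinct root hyperplanes, or $\alpha(y_0)=\alpha(y_1)=0$ for some $\alpha$. This gives $\eta=O(q^{-2})$. ∎

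## 5. Higgs bundles

Fix the element $a_0\in\mathfrak c_H(O)$ for which we want to prove the theorem, and put $\beta=v(R(a_0))$.

### 5.1. The curve

We need an étale $\Gamma$-cover $X'\to X$ of smooth projective geometrically connected curves over $k$, with two points $v_0,\infty\in X(k)$. Frobenius at $v_0$ should be the generator of $\Gamma$, and $\infty$ should split.

If $m=1$, take $\mathbb P^1$. Otherwise, Grunwald–Wang gives a cyclic extension of $k(x)$ of degree $m$, inert at $0$ and split at $\infty$. Choose $\psi\in k(x)$ with simple zeros at the ramified places and $\psi(0)=\psi(\infty)=1$. Let $X$ have function field $k(x)(\psi^{1/m})$. By Abhyankar's lemma the extension becomes unramified over $X$, and it has the required points.

Fix $\infty'\in X'(k)$ above $\infty$. Twisting by $X'$ spreads $G$, $H$, $\mathfrak c$ and $\mathfrak c_H$ over $X$, and we recover the original objects at $v_0$. Let $g$ be the genus of $X$.

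Let $\mathcal L=\mathcal O(2D_0)$ have degree $d$, with $D_0$ disjoint from $v_0$ and $\infty$. Since $p\nmid m$, the action of $\Gamma$ on $\mathfrak t/W_H$ is linear in suitable homogeneous coordinates. Twisting also by $\mathcal L$ therefore gives a vector bundle $\mathfrak c_{H,\mathcal L}=\bigoplus_{i\ge1}\mathcal V_i\otimes\mathcal L^i$, with fixed bundles $\mathcal V_i$ of degree $0$.

Choose $d>\max(2g-2,\beta)$ so large that
$$H^1\big(X_{\bar k},\mathfrak c_{H,\mathcal L}(-\Delta)\big)=0\quad\text{for all effective }\Delta\text{ of degree}\le(\beta+2)(2\beta+3).\tag{4}$$
Let $A_H$ be the affine space of sections of $\mathfrak c_{H,\mathcal L}$, and define $A_G$ likewise. By Riemann–Roch,
$$\dim A_H=r(d+1-g)+|\Phi_H|\,d/2.\tag{5}$$

### 5.2. The base

Let $B_G$ be the variety of pairs $b=(a,y_\infty)$, where $a\in A_G$ and $y_\infty\in\mathfrak t$ is a $G$-regular lift of $a(\infty')$. Define $B_H$ likewise, still requiring $G$-regularity. These varieties are étale over $A_G$ and $A_H$.

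The group $\widetilde W$ acts on the total space $\mathfrak t_{\mathcal L}$ of $\mathfrak t\otimes\mathcal L$ over $X'$, with quotient $\mathfrak c_{\mathcal L}$. Pulling back along $a$ gives a cover of $X$ that is generically a $\widetilde W$-torsor, with base point $(\infty',y_\infty)$. Let $Y_b$ be the normalization of the component through this point, and $\Pi_b\subset\widetilde W$ its Galois group. Because of the base point, $\Pi_b$ does not change when the constant field is extended. It maps onto $\Gamma$.

Call $b$ *anisotropic* if $\Lambda^{\Pi_b}=0$. For $b\in B_H$, the *excess* of $b$ is the degree of the divisor of $R(a)$ minus its number of distinct geometric points. The points of excess at most $\beta$ form an open subset $B_H^\flat$.

**Lemma 5.**

1. *The map $\nu:B_H\to B_G$ is finite and injective on geometric points. Its image consists of the $b$ such that $\Pi_b$ fixes $\kappa$.*
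2. *The anisotropic points form an open subset of $B_G$.*
3. *Every point of $B_H^\flat$ is anisotropic.*

*Proof.* Let $S\subset\widetilde W$ be a subgroup mapping onto $\Gamma$. The sections of $\mathfrak t_{\mathcal L}/S\to X$ form a closed cone $A_S$ in a positively graded vector space. The map $A_S\to A_G$ is homogeneous, and only the origin maps to the origin. So it is finite. Adding the lift $y_\infty$ gives a finite map $B_S\to B_G$.

A point $b$ lifts to $B_S$ exactly when $\Pi_b\subset S$, and the lift is then unique. At the generic point of $X$ this is Galois theory, and a generic lift extends over $X$ by finiteness. Taking $S=\widetilde W_H$ and using (2) proves 1. Taking for $S$ the finitely many stabilizers of nonzero elements of $\Lambda$ that map onto $\Gamma$ proves 2.

For 3, suppose that $\Pi_b\subset\widetilde W_H$ fixes $\lambda\ne0$. Since $\widetilde W_H=W_H\Pi_b$, (2) shows that some root of $H$ is nonzero on $\lambda$. The product of the roots $\alpha\in\Phi_H$ with $\alpha(\lambda)>0$ is $\Pi_b$-invariant. It therefore descends from $Y_b$ to a nonzero section of $\mathcal L^j$ on $X$, for some $j\ge1$. Its square divides $R(a)$, so the excess is at least $d>\beta$. ∎

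Remove the closed set $\nu(B_H\setminus B_H^\flat)$ from the anisotropic locus of $B_G$. We obtain an open set $U$ with $\nu^{-1}(U)=B_H^\flat$.

### 5.3. The total space

A Higgs bundle is a $G$-bundle $E$ on $X$ with a section $\phi$ of $\operatorname{ad}E\otimes\mathcal L$. Let $f_G:\mathcal M_G\to U$ be the stack of triples $(E,\phi,y_\infty)$ with $(\chi(\phi),y_\infty)\in U$. Define $f_H:\mathcal M_H\to B_H^\flat$ likewise. The rest of this section and §6 apply equally to $H$.

**Proposition 6.** *$\mathcal M_G$ is a smooth Deligne–Mumford stack of dimension $d\dim G$, and $f_G$ is proper.*

*Proof. Smoothness.* Deformations are governed by the complex $\operatorname{ad}\phi:\operatorname{ad}E\to\operatorname{ad}E\otimes\mathcal L$, in degrees $0$ and $1$.

Let $\mathcal N$ be a line bundle. A section of $\operatorname{ad}E\otimes\mathcal N$ commuting with $\phi$ gives a $\Pi_b$-equivariant rational section of $\mathfrak t\otimes\mathcal N$ on $Y_b$. This section has no poles, because its $W$-invariant polynomials have none.

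For $\mathcal N=\mathcal O$, it is a constant in $\mathfrak t^{\Pi_b}$. That space is zero, because $\Lambda^{\Pi_b}=0$ and $p\nmid|\Pi_b|$. Thus $\mathbb H^0=0$. For $\mathcal N=\Omega_X\otimes\mathcal L^{-1}$, it vanishes because $\deg\mathcal N<0$. This second argument also works on $X'$, where $\operatorname{ad}E$ is self-dual, so Serre duality gives $\mathbb H^2=0$. Riemann–Roch gives $\dim\mathbb H^1=d\dim G$.

*Finite type.* Pull $E$ back to a $\mathbb G$-bundle on $X'$, and let $\mu\in\Lambda\otimes\mathbb Q$ be its dominant Harder–Narasimhan type. By uniqueness $\mu$ is $\theta$-invariant, so its central component vanishes by (2). Semistable bundles for Levi subgroups are bounded up to central twist. Hence the Harder–Narasimhan reduction refines to a Borel reduction of degree $\mu+O(1)$.

Suppose $\alpha(\mu)$ is very large for a simple root $\alpha$. Let $P$ be the standard parabolic subgroup obtained by deleting the $\theta$-orbit of $\alpha$. The induced $P$-reduction descends to $X$. On $X'$, the bundle $(\mathfrak g/\mathfrak p)_E\otimes\mathcal L$ is filtered by line bundles of negative degree, so $\phi$ lies in $\mathfrak p_E$. The generic centralizer of $\phi$ then lies in a proper parabolic subgroup, contradicting anisotropy. So $\mu$ is bounded. By (F5), the bundles, their descent data and their Higgs fields form a family of finite type.

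*Valuative criterion.* Let $S$ be the spectrum of a complete discrete valuation ring with algebraically closed residue field, and let $b\in U(S)$. Let $\eta$ be the generic point of the special fibre of $X\times S$. Near $\eta$ the section $a$ is regular semisimple. There, Higgs bundles above $a$ are the same as torsors under the centralizer torus $T$ of $\epsilon(a)$.

Take a Higgs bundle above $a$ on the generic fibre of $X\times S$. By (F2), after a finite extension of $S$ it is generically isomorphic to $\epsilon(a)$. Gluing the two extends it over $\eta$, and hence outside finitely many closed points. The bundle extends across these points by (F5), and $\phi$ extends by normality.

Now take two extensions and an isomorphism between them on the generic fibre. Over the strict henselization at $\eta$, the isomorphisms form a trivial torsor under a split torus. So the given isomorphism has a valuation in $\Lambda$. This valuation is invariant under the Galois group of the residue field of $\eta$. It is zero, because the special point of $b$ is anisotropic. Thus the isomorphism extends over $\eta$. It extends everywhere, because the scheme of isomorphisms is affine over the normal scheme $X\times S$. ∎

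Let $z$ be a local parameter at $\infty$. On the formal disc at $\infty$, the lift $y_\infty$ identifies the centralizer of $\phi$ with the split torus $\Lambda\otimes\mathbb G_m$, also in families. Regluing $(E,\phi)$ by $\lambda(z)$ defines an action of $\Lambda$ on the coarse space of $\mathcal M_G$ over $U$.

The complex $Rf_{G*}\bar{\mathbb Q}_\ell$ has a finite-dimensional endomorphism algebra, so it splits into generalized eigen-summands for $\Lambda$. For a character $\xi$ of $\Lambda$, take the summand on which each $\lambda^*$ has eigenvalue $\xi(\lambda)^{-1}$. Let $\mathcal K_G^\xi$ be the class in the Grothendieck group of its Tate twist by
$$d_G=r(g-1)+|\Phi|\,d/2.$$
By Proposition 6 and (F6),
$$\mathbb D\,\mathcal K_G^\xi=\mathcal K_G^{\xi^{-1}}(s),\qquad s=d\dim G-2d_G=r(d+2-2g).\tag{6}$$
The integer $s$ is the same for $G$ and for $H$.

## 6. Counting points

Let $b=(a,y_\infty)$ be a point of $U$ over a finite field, which in this section we call $k$. Put $K=k(X)$ and $\breve K=\bar k(X)$. Choose the Kostant section to be $\Gamma$-equivariant, and let $T$ be the centralizer of $\gamma=\epsilon(a)\in\mathfrak g(K)$. Then $X_*(T)=\Lambda$, with Galois action through $\Pi=\Pi_b$, and $T$ is split at $\infty$.

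At each place $v$, trivializing $\mathcal O(D_0)$ turns $a$ into an element $a_v\in\mathfrak c(O_v)$. By (F1), it turns $\gamma$ into a $G(K_v)$-conjugate of $\epsilon(a_v)$.

**Lemma 7.** *The following sequence is exact:*
$$0\to\ker^1(K,T)\to T(\breve K)_\sigma\to\bigoplus_v\Lambda_{{\rm Gal}_v}\to\Lambda_\Pi\to0.$$

*Proof.* Each of the last three terms is a right exact functor of the $\Pi$-lattice $\Lambda$. For $T(\breve K)_\sigma$ this follows from (F2). A free presentation therefore reduces exactness at the last two terms to the lattice $\mathbb Z[\Pi]$. There it says that the degree identifies $\operatorname{Pic}(Y_{b,\bar k})_\sigma$ with $\mathbb Z$. This is Lang's theorem for the Jacobian of $Y_b$.

Suppose $\tau\in T(K\otimes k_n)$ has trivial local classes. Then $\tau\,\sigma(\tau)\cdots\sigma^{n-1}(\tau)\in T(K)$ has torsion Kottwitz invariant at every place. It is thus everywhere bounded, and so has finite order. Hence $\tau$ defines a continuous cocycle of $\operatorname{Gal}(\bar k/k)$. Since $H^1(\operatorname{Gal}(\bar k/k),T(\breve K))=H^1(K,T)$, the kernel is $\ker^1(K,T)$. ∎

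**Proposition 8.** *The trace of Frobenius on $\mathcal K_G^\xi$ at $b$ is zero unless $\Pi$ fixes $\xi$. In that case, with $L$ and $L_v$ as in (F3), it equals*
$$L\cdot\prod_v I_G^\xi(a_v)/L_v.$$

*Proof.* Put $\breve K_v=K_v\widehat\otimes_k\bar k$ and
$$\mathcal X_v=\{g\in G(\breve K_v)/G(\breve O_v):\operatorname{Ad}(g)^{-1}\gamma\in(\mathfrak g\otimes\mathcal L)(\breve O_v)\}.$$
Let $\mathcal X$ be the restricted product of these sets. By (F2), every Higgs bundle above $a$ over $\bar k$ is generically isomorphic to $\gamma$. By gluing, the groupoid $f_G^{-1}(b)(\bar k)$ is $[T(\breve K)\backslash\mathcal X]$. An element $\lambda\in\Lambda$ acts through $\lambda(z)\in T(K_\infty)$.

By (F4), some compact open subgroup of $T(\mathbb A)$ acts trivially on $\mathcal X$. Since $T(K)\backslash T(\mathbb A)$ is compact, $\lambda$ has finite order on the reduced coarse fibre. So the trace of $\lambda^*\circ\mathrm{Frob}$ on the cohomology of the fibre is the number $N(\lambda)$ of isomorphism classes fixed by $\lambda\sigma$. Automorphism groups are finite, so $N(\lambda)$ is also the mass of the fixed-point groupoid
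$$\coprod_{\tau\in T(\breve K)_\sigma}\big[T(K)\backslash\mathcal X^{\tau\lambda\sigma}\big].$$

For $\tau_v\in T(\breve K_v)$, put
$$J_v(\tau_v)=\sum_{x\in T(K_v)\backslash\mathcal X_v^{\tau_v\sigma}}\operatorname{vol}(\operatorname{Stab}x)^{-1},$$
using the measure $L_v\omega_{T,v}$. This depends only on the class of $\tau_v$ in $\Lambda_{{\rm Gal}_v}$. Decomposing into $T(\mathbb A)$-orbits gives
$$N(\lambda)=\operatorname{vol}\big(T(K)\backslash T(\mathbb A)\big)\sum_{\tau\in T(\breve K)_\sigma}\ \prod_vJ_v((\tau\lambda)_v).$$

By Lang's theorem, a fixed point of $\tau_v\sigma$ has a representative $g$ with $\tau_v\sigma(g)=g$. Then $\operatorname{Ad}(g)^{-1}\gamma$ is rational, with invariant $\tau_v$. So $J_v(\tau_v)$ is the orbital integral of the rational class with that invariant, or zero if there is no such class. Hence
$$\sum_{\tau_v}\xi(\tau_v)J_v(\tau_v)=|D_G(a_v)|_v^{-1/2}\,I_G^\xi(a_v)/L_v.$$
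All these sums are finite. At almost every place, $J_v$ is the indicator function of $0$.

By Lemma 7, the sum over $\tau$ runs $|\ker^1(K,T)|$ times through the families $(\tau_v)$ whose sum in the finite group $\Lambda_\Pi$ is $\lambda$. Apply Fourier inversion on $\Lambda_\Pi$, Ono's formula (F3), and the identity $\prod_v|D_G(a_v)|_v^{-1/2}=q^{|\Phi|d/2}$. The result is
$$N(\lambda)=q^{d_G}L\sum_{\xi:\Lambda_\Pi\to\mathbb C^\times}\xi(\lambda)^{-1}\prod_vI_G^\xi(a_v)/L_v.$$
The proposition follows from the linear independence of the characters of $\Lambda$. ∎

## 7. The duality argument

Let $b=(a,y_\infty)$ be a point of $B_H^\flat$ over a finite field. Put $\delta(b)=\sum_v\delta(a_v)\deg v$, and call $b$ *simple* if every $a_v$ is simple. With $h$ as in (F3) and $s$ as in (6), formula (5) gives
$$s+h+\delta(b)=\dim B_H.\tag{7}$$

**Lemma 9.** *For $j\ge0$, the number of non-simple $b\in B_H^\flat(k_n)$ with $\delta(b)\ge j$ is $O(q^{n(\dim B_H-j-1)})$.*

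*Proof.* List the places $v_1,\dots,v_l$ of $X_{k_n}$ at which $a_v$ is non-simple or $\delta(a_v)>0$, starting with a non-simple one. By Lemma 2 and the bound on the excess, each has $2\le v(R)\le\beta+1$, and their degrees $f_i$ sum to at most $\beta$. So there are only finitely many possibilities for the $f_i$ and the $\delta_i=\delta(a_{v_i})$. Fix them, with $\sum f_i\delta_i\ge j$.

There are $O(q^{n\sum f_i})$ choices of places. By Lemma 1, the conditions at $v_i$ depend only on $a$ modulo the $(2\beta+3)$-rd power of the maximal ideal. By (4), these jets are jointly equidistributed as $a$ runs over $A_H(k_n)$. By Lemma 4, the proportion of sections satisfying the conditions is
$$O\Big(q^{-nf_1}\prod_iq^{-nf_i(\delta_i+1)}\Big).$$
Each section has at most $|W|$ lifts to $B_H$. Multiplying these bounds proves the lemma. ∎

**Proposition 10.** *For every point $b$ of $B_H^\flat$ over a finite field,*
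$$\prod_ve_G(a_v)=\prod_ve_H(a_v).$$

*Proof.* Consider the two classes on $U$
$$\mathcal E=\mathcal K_G^\kappa-\nu_*\mathcal K_H^1,\qquad \mathcal E'=\mathcal K_G^{\kappa^{-1}}-\nu_*\mathcal K_H^1.$$
By (6) and the finiteness of $\nu$, we have $\mathbb D\mathcal E=\mathcal E'(s)$. By Proposition 8 and Lemma 5, their trace functions are complex conjugate and vanish outside $\nu(B_H^\flat)$. At $\nu(b)$, the trace of $\mathcal E$ is
$$L\cdot\Big(\prod_ve_G(a_v)-\prod_ve_H(a_v)\Big).\tag{8}$$
Since $L\neq0$, we must show that $\mathcal E=0$.

Suppose not, and let $Z$ be the closure of the set of points where the trace is nonzero. After shrinking $U$, we may assume that $Z$ is nonempty, smooth and connected, and that $\mathcal E$ and $\mathcal E'$ are direct images of virtual lisse sheaves on $Z$. Put $j=\dim B_H-\dim Z\ge0$. On $Z$, duality reads
$$\mathcal E^\vee(\dim Z)=\mathcal E'(s).\tag{9}$$

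**Claim.** *If $\nu(b)\in Z$ and $\delta(b)<j$, then the trace of $\mathcal E$ at $\nu(b)$ is zero.*

Let $b$ be defined over a field with $Q$ elements. For $n\in\mathbb Z$, let $E(n)$ be the trace of the $n$-th power of Frobenius on the stalk of $\mathcal E$ at $\nu(b)$. This is an exponential polynomial. By (9),
$$|E(-n)|=Q^{n(\dim Z-s)}\,|E(n)|.$$

Only the finitely many zeros of $D_G(a)$ contribute to the products in (8). Choose $m'$ divisible by their degrees and by the integers that Lemma 3 attaches to them. For $n>0$ prime to $m'$, each of these places remains a single place in the constant extension of degree $n$. By (8), (F3) and Lemma 3,
$$E(n)=L(n)\,e(n),\qquad L(n)=\prod_{i=1}^{2h}\big(1-(z_i/Q)^n\big),$$
where $e$ is an exponential polynomial bounded for $n>0$. By (E1), this identity holds for all integers $n$ prime to $m'$, including negative ones.

Since $|z_i|=Q^{1/2}$, we have $|L(-n)|=Q^{nh}|L(n)|\ne0$. Dividing and using (7), we get
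$$|e(-n)|=Q^{n(\dim Z-s-h)}\,|e(n)|=Q^{n(\delta(b)-j)}\,|e(n)|.$$
So on the progression $1+m'\mathbb Z$, the function $e$ is bounded at $+\infty$ and tends to $0$ at $-\infty$. By (E2), $e(1)=0$. This proves the claim.

By Lemma 2, the trace (8) also vanishes when $b$ is simple. So the points of $Z(k_n)$ with nonzero trace come from non-simple $b$ with $\delta(b)\ge j$. By Lemma 9, there are $O(q^{n(\dim Z-1)})$ of them.

On the other hand, the character of the virtual lisse sheaf $\mathcal E|_Z$ is a nonzero continuous function on $\pi_1(Z)$. It is therefore nonzero on a nonempty open set stable under conjugation. By Chebotarev's theorem, for some $\eta>0$ and infinitely many $n$, the trace is nonzero at no fewer than $\eta\,q^{n\dim Z}$ points of $Z(k_n)$. This is a contradiction. ∎

## 8. Proof of the theorem

Let $A_0\subset A_H$ be the affine subspace of sections congruent to $a_0$ modulo $t^{2\beta+1}$ at $v_0$.

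The divisor of $R$ is reduced. So at any geometric point $x\neq v_0$, vanishing of $R(a)$ to order at least $2$ is a condition of codimension at least $2$ on the $1$-jet of $a$. By (4), it also has codimension at least $2$ in $A_0$. Letting $x$ vary over the curve, we find a dense open subset of $A_0$ on which $R(a)$ has only simple zeros away from $v_0$. Such sections have excess at most $\beta$.

By (4), the preimage of $A_0$ in $B_H$ is an affine-space bundle over the $G$-regular locus of $\mathfrak t$, so it is geometrically irreducible. By Lang–Weil, for every large $n$ it has a $k_n$-point $b$ above the open subset just found.

Apply Proposition 10 to $b$. At each $v\ne v_0$, the two local factors are equal and nonzero by Lemma 2. Cancelling them, and using Lemma 1 at $v_0$, gives
$$e_G(a_0;F_n)=e_H(a_0;F_n)\qquad\text{for all large }n.$$
By Lemma 3, both sides are exponential polynomials on the positive integers $n\equiv1\pmod{m'}$. By (E1), they agree at $n=1$. Therefore $I_G^\kappa(a_0)=I_H^1(a_0)$. ∎
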